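\documentclass[12pt]{amsart}
\usepackage[margin=1in]{geometry}
\usepackage{amssymb,mathtools,mathrsfs,enumerate}
\usepackage[colorlinks]{hyperref}
\numberwithin{equation}{section}
\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\newcommand{\bC}{\mathbf C}
\newcommand{\bF}{\mathbf F}
\newcommand{\bP}{\mathbf P}
\newcommand{\bQ}{\mathbf Q}
\newcommand{\bR}{\mathbf R}
\newcommand{\bZ}{\mathbf Z}
\newcommand{\Gm}{\mathbf G_{\mathrm m}}
\newcommand{\cD}{\mathcal D}
\newcommand{\cO}{\mathcal O}
\newcommand{\cU}{\mathcal U}
\newcommand{\cV}{\mathcal V}
\newcommand{\cX}{\mathcal X}
\newcommand{\cY}{\mathcal Y}
\newcommand{\cZ}{\mathcal Z}
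\newcommand{\sA}{\mathscr A}
\newcommand{\sE}{\mathscr E}
\newcommand{\sH}{\mathscr H}
\newcommand{\sK}{\mathscr K}
\newcommand{\rd}{\mathrm d}
\newcommand{\dr}{\mathrm{dR}}
\newcommand{\rig}{\mathrm{rig}}
\newcommand{\an}{\mathrm{an}}
\newcommand{\cl}{\mathrm{cl}}
\newcommand{\RG}{\mathrm R\Gamma}
\DeclareMathOperator{\dlog}{dlog}
\DeclareMathOperator{\Res}{Res}
\DeclareMathOperator{\Hom}{Hom}

\begin{document}

\title[Logarithmic forms and Poincar\'e duality]{Logarithmic forms of top degree and Poincar\'e duality for non-Archimedean spaces}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $X$ be a smooth analytic space of dimension $n$ over $\bC_p$. We prove that the weight $2n$ part of its top de Rham cohomology sheaf is generated by logarithmic forms, as Y.~Liu hoped. We deduce Poincar\'e duality between the bidegrees $(n,q)$ and $(0,n-q)$ of the tropical Dolbeault cohomology of Chambert-Loir and Ducros. The space $X$ need not be proper or algebraic, and nothing is assumed about its reduction. We also construct a multiplicative map from tropical Dolbeault cohomology to de Rham cohomology. The logarithmic forms are produced by a spectral estimate for hyperplane sections over large finite fields.
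\end{abstract}

\maketitle
\setcounter{tocdepth}{1}\tableofcontents

\section{Introduction}

Let $X$ be a smooth Berkovich space over $\bC_p$ of pure dimension $n\geq1$. Closed analytic forms on $X$ need not be locally exact, and the defect is measured by the \emph{de Rham cohomology sheaves}
\[\sH^q_X=\Omega^{q,\cl}_X/\rd\Omega^{q-1}_X.\]
Their simplest sections are the $\bC_p$-linear combinations of the forms $\dlog f_1\wedge\dots\wedge\dlog f_q$ with $f_i$ invertible. These generate a subsheaf $\Upsilon^q_X$.

Liu \cite[Theorem 1.1]{Liu} constructed a functorial \emph{weight decomposition}
\[\sH^q_X=\bigoplus_{q\leq w\leq 2q}(\sH^q_X)_w\]
in the analytic and in the \'etale topology. He showed that $\Upsilon^q_X\subset(\sH^q_X)_{2q}$, with equality for $q=1$, which settled a question of Berkovich \cite{Ber07}. In the proof of \cite[Proposition 6.5]{Liu} he expressed the hope that equality also holds for $q=n$. This is our first result.

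\begin{theorem}\label{th:log}
We have $\Upsilon^n_X=(\sH^n_X)_{2n}$, both in the analytic and in the \'etale topology.
\end{theorem}

\begin{corollary}
The sheaf $\Upsilon^n_X$ is a functorial direct summand of $\Omega^n_X/\rd\Omega^{n-1}_X$. If $n=2$, then $\Upsilon^q_X=(\sH^q_X)_{2q}$ for every $q$.
\end{corollary}

From now on we use the analytic topology. Let $(\sA_X^{\bullet,\bullet},\rd',\rd'')$ be the bicomplex of real forms of Chambert-Loir and Ducros \cite{CLD}. Write $H^{q,q'}_\sA(X)$ for the $\rd''$-cohomology of its global sections, and $H^{q,q'}_{\sA,c}(X)$ for the version with compact support. The main question left open in \cite{Liu} is whether these groups satisfy Poincar\'e duality. We answer it for the first and last rows of the bicomplex.

\begin{theorem}\label{th:duality}
Suppose that $X$ is paracompact. For every $q$, the pairing $(\alpha,\beta)\mapsto\int_X\alpha\wedge\beta$ induces an isomorphism
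\[H^{n,q}_\sA(X)\xrightarrow{\ \sim\ }\Hom_\bR\bigl(H^{0,n-q}_{\sA,c}(X),\bR\bigr)=\Hom_\bR\bigl(H^{n-q}_c(X,\bR),\bR\bigr).\]
\end{theorem}

Since this applies to open subsets, it says that $(\sA_X^{n,\bullet},\rd'')[n]$ is the dualizing complex of the topological space $X$. In other words, the sheaf of $\rd''$-closed $(n,0)$-forms plays the role of an orientation sheaf.

Duality was known for tropical manifolds \cite{JSS}, and for Mumford curves and certain open subsets of them \cite{JW}. Jell \cite{Jel19} determined when it holds for a smooth projective curve. It can fail when the residue field is not algebraic over a finite field, so some condition on the ground field is necessary.

\begin{corollary}\label{co:proper}
If $X$ is proper, then $H^{n,q}_\sA(X)$ has finite dimension and its pairing with $H^{0,n-q}_\sA(X)$ is perfect. On a connected proper smooth scheme over $\bC_p$, the tropical cycle class $\cl_\sA(\cZ)$ of a zero-cycle vanishes if and only if $\deg\cZ=0$.
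\end{corollary}

The passage from Theorem \ref{th:log} to Theorem \ref{th:duality} uses a lift of the weight decomposition to the de Rham complex itself (Proposition \ref{pr:derived}). This lift gives a decomposition $H^i_\dr(X)=\bigoplus_wH^i_\dr(X)_w$, and it leads to a comparison in all bidegrees. Fix a field embedding $\bR\hookrightarrow\bC_p$.

\begin{theorem}\label{th:compare}
Suppose that $X$ is proper. There are $\bC_p$-linear maps
\[\gamma\colon H^{q,q'}_\sA(X)\otimes_\bR\bC_p\to H^{q+q'}_\dr(X)_{2q},\]
compatible with products up to sign, with the following properties.
\begin{enumerate}
\item The map $\gamma$ is bijective for $q=0$ and for $q=n$.
\item Let $X=\cX^\an$ for a proper smooth scheme $\cX$, and let $\cZ$ be an algebraic cycle of codimension $q$. Then $\gamma(\cl_\sA(\cZ))$ is, up to sign, the weight $2q$ component of $\cl_\dr(\cZ)$.
\item If moreover $\cl_\dr(\cZ)=0$, then $\cl_\sA(\cZ)$ annihilates $H^{n-q,q'}_\sA(X)$ for all $q'$. In particular, $\int_{\cZ^\an}\omega=0$ for every $\rd''$-closed $(n-q,n-q)$-form $\omega$.
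\end{enumerate}
\end{theorem}

The last assertion is \cite[Theorem 1.7]{Liu} when $\cX$ and $\cZ$ are defined over a finite extension of $\bQ_p$. The case $q=0$ of (1) is a de Rham counterpart of a theorem of Berkovich \cite{Ber00}.

Theorem \ref{th:log} reduces to a statement about the residue field (Theorem \ref{th:rigid}): on a smooth variety of dimension $d$ over $\overline\bF_p$, rigid cohomology classes of degree $d$ and weight $2d$ become logarithmic on an \'etale neighborhood of the generic point. Statements of this kind are predicted by conjectures of Beilinson and Jannsen \cite{Jan}. In degree one, the required functions exist because Picard varieties have finitely many points over a finite field. In higher degree, we obtain them by counting. Over a large finite field, a positive proportion of the zero-dimensional linear sections consist of rational points only. We show that these sections span the space of residues that we need, by proving that an associated quadratic form is positive definite. The idea of deriving exactness from such an estimate goes back to Garland \cite{Gar}.

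\begin{remark}
\begin{enumerate}
\item We do not decide whether $\Upsilon^q_X=(\sH^q_X)_{2q}$ for $1<q<n$. Nor do we prove duality in the remaining bidegrees.
\item In the analytic topology, Theorem \ref{th:log} needs the ground field to be algebraically closed. Let $p$ be odd and let $a\in\bZ_p^\times$ be a nonsquare. At the Gauss point of $\bP^1_{\bQ_p}$, the form $\rd T/(T^2-a)$ has opposite nonzero residues in two conjugate directions. A $\bQ_p$-linear combination of forms $\dlog f$ has equal residues there.
\end{enumerate}
\end{remark}

Section \ref{ss:rigid} collects what we need about residues in rigid cohomology. Section \ref{ss:finite} contains the spectral estimate. In Section \ref{ss:log} we construct the logarithmic forms and prove Theorem \ref{th:log}. We split the de Rham complex by weights in Section \ref{ss:weight}, and prove the remaining results in Section \ref{ss:duality}.

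\subsection*{Conventions and Notation}
\begin{itemize}
\item Analytic spaces are Hausdorff and strictly $\bC_p$-analytic. Smooth spaces have no boundary. Numbered references to \cite{Liu} follow the version of February 2017.
\item We put $\bF=\overline\bF_p$. For $x\in X$, we write $s(x)$ for the transcendence degree over $\bF$ of the residue field of $\mathcal H(x)$, and $t(x)$ for the rational rank of $|\mathcal H(x)^\times|/|\bC_p^\times|$.
\item A family of effective divisors on a smooth variety is \emph{transversal} if any $j$ of its members meet in a smooth subscheme of pure codimension $j$, possibly empty. The members need not be connected.
\item Tuples which generate a space of chains are always taken to be alternating. A hat indicates an omitted entry.
\end{itemize}

\section{Review of rigid cohomology}\label{ss:rigid}

For a smooth variety $\cU$ over $\bF$, let $H^i_\rig(\cU)$ be its rigid cohomology with coefficients in $\bC_p$. We use the following standard facts; see \cite{LS} and the references in \cite[\S2]{Liu}.
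\begin{itemize}
\item Frobenius gives a functorial and multiplicative decomposition $H^i_\rig(\cU)=\bigoplus_wH^i_\rig(\cU)_w$. The class $\dlog f$ of a unit has weight $2$.
\item If $\cU$ is projective, then $H^i_\rig(\cU)$ has weight $i$. If $\cU$ is affine, then it vanishes for $i>\dim\cU$.
\item For a smooth divisor $D\subset\cU$, there is an exact Gysin sequence
\[H^i_\rig(\cU)\to H^i_\rig(\cU\setminus D)\xrightarrow{\Res_D}H^{i-1}_\rig(D).\]
The residue lowers weights by $2$, is linear over $H^\bullet_\rig(\cU)$ up to sign, and commutes with \'etale pullback. It sends $\dlog t$ to $1$ if $t$ is an equation of $D$.
\item Residues along transversal divisors anticommute. On a connected proper curve, the residues of a class of degree one add up to zero.
\end{itemize}

Let $\cX$ be a connected smooth projective variety over $\bF$ of dimension $d$. A \emph{corner} $(P;D_1,\dots,D_d)$ consists of a transversal family of $d$ divisors and a point $P$ of their intersection. Let $D$ be a strict normal crossing divisor and let $\omega\in H^d_\rig(\cX\setminus D)$. At a corner $\xi$ formed by components of $D$ there is an iterated residue $\Res_\xi\omega\in\bC_p$. We normalize it so that $\dlog t_1\cup\dots\cup\dlog t_d$ has residue $1$, where $t_i$ is a local equation of $D_i$. Put
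\[z_\omega=\sum_\xi(\Res_\xi\omega)\,\xi,\]
with one corner for each point that lies on $d$ components of $D$.

\begin{lemma}[compare {\cite[Lemma 4.1]{Liu}}]\label{le:injective}
If $\omega$ has weight $2d$ and $z_\omega=0$, then $\omega=0$.
\end{lemma}

\begin{proof}
The case $d=0$ is clear. We induct on $d$, and then on the number of components of $D$. If $d\geq1$ and $D$ is empty, then purity gives $\omega=0$. Otherwise, the residue of $\omega$ along one component has weight $2d-2$ and zero iterated residues, so it vanishes. Hence $\omega$ extends across that component. The extension can be chosen of weight $2d$, and its iterated residues are among those of $\omega$. It is therefore zero.
\end{proof}

Let $\pi\colon\cX'\to\cX$ be an alteration with $\cX'$ smooth and projective, and let $D'$ be a strict normal crossing divisor on $\cX'$. Fix a corner $\xi=(P';D'_1,\dots,D'_d)$ of $D'$. For a divisor $G$ on $\cX$ whose support has preimage inside $D'$, let $m_\xi(G)\in\bZ^d$ be the vector of multiplicities of $\pi^*G$ along $D'_1,\dots,D'_d$. On corners formed by such divisors, define
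\begin{equation}\label{eq:ev}
\mathrm{ev}_\xi(P;D_1,\dots,D_d)=
\begin{cases}\det\bigl(m_\xi(D_1),\dots,m_\xi(D_d)\bigr)&\text{if }P=\pi(P'),\\0&\text{otherwise,}\end{cases}
\end{equation}
and extend linearly.

\begin{lemma}\label{le:pullback}
If $\pi^{-1}D\subset D'$, then $\Res_\xi\pi^*\omega=\mathrm{ev}_\xi(z_\omega)$.
\end{lemma}

\begin{proof}
Choose \'etale coordinates $t_1,\dots,t_d$ at $P=\pi(P')$ in which $D$ is given by $t_1\cdots t_m=0$. We claim that, on some \'etale neighborhood $\cV$ of $P$, a class of any degree on the complement of $D$ can be written as
\begin{equation}\label{eq:local}
\omega=\sum_{I\subset\{1,\dots,m\}}\omega_I\cup\dlog t_I,\qquad\omega_I\in H^\bullet_\rig(\cV).
\end{equation}
Here $\dlog t_I$ is the product of the $\dlog t_i$ for $i\in I$. Indeed, \'etale locally there is a retraction $\rho$ onto $\{t_m=0\}$ which preserves the other coordinates. Let $\eta$ be the residue of $\omega$ along $\{t_m=0\}$. For a suitable sign, $\omega\pm\rho^*\eta\cup\dlog t_m$ has zero residue and so extends across $\{t_m=0\}$. Induction on $m$, applied to this extension and to $\rho^*\eta$, proves the claim.

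If $m=d$, then the iterated residue of \eqref{eq:local} is the constant $\omega_{\{1,\dots,d\}}$. Near $P'$, each $\pi^*t_i$ with $i\leq m$ is a unit times a monomial in local equations of the $D'_j$. Substituting into \eqref{eq:local} gives an expression of the same shape for $\pi^*\omega$. Its top coefficient is $0$ if $m<d$. If $m=d$, it is $\omega_{\{1,\dots,d\}}$ times the determinant of the exponents.
\end{proof}

\section{Hyperplane sections over finite fields}\label{ss:finite}

Keep $\cX$ as above, with $d\geq1$. Let $L$ be the tenth power of a very ample line bundle. We call the members of $|L|\simeq\bP^N$ \emph{hyperplanes}. For distinct points $x_i$ and integers $a_i\geq0$ with $\sum a_i\leq11$, the map
\begin{equation}\label{eq:jets}
H^0(\cX,L)\to\bigoplus_iL\otimes\cO_\cX/\mathfrak m_{x_i}^{a_i}
\end{equation}
is surjective. For a set $B$ of at most three points, let $\bP_B\subset|L|$ be the space of hyperplanes containing $B$. The usual dimension count with \eqref{eq:jets} gives the following form of Bertini's theorem.
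\begin{itemize}
\item[(B)] Given a transversal family such that no point of $B$ lies on $d$ of its members, the family stays transversal when a general $H\in\bP_B$ is added.
\end{itemize}

We write $Q$ for the cardinality of a large finite field $\bF_Q$ over which the fixed data are defined. The word \emph{rational} means defined over $\bF_Q$. All curves and exceptional loci below vary in families of finite type, so the implied constants depend only on the fixed data.

\begin{lemma}\label{le:split}
Let $C_1,\dots,C_l\subset\cX$ be distinct connected smooth projective curves defined over $\bF_Q$. Let $B$ be a set of at most three rational points, and put $e'_i=\deg L|_{C_i}-\#(B\cap C_i)$. Among the rational $H\in\bP_B$, the proportion which meet every $C_i$ transversally and only in rational points is
\[\prod_i\frac1{e'_i!}+O(Q^{-1/2}).\]
\end{lemma}

\begin{proof}
Over a dense open subset of $\bP_B$, the points of $(H\cap C_i)\setminus B$ form a finite \'etale cover of degree $e'_i$. Let $G\subset\prod_i\mathfrak S_{e'_i}$ be the geometric monodromy group. We show that equality holds, by the classical uniform position argument.

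By \eqref{eq:jets}, the triples $(H,x,y)$ with $x\neq y$ in $(H\cap C_i)\setminus B$ form an irreducible variety. So $G$ is doubly transitive on the $i$-th set of sheets.

Choose $x\in C_i\setminus B$ outside the other curves. By \eqref{eq:jets}, a general $H\in\bP_B$ tangent to $C_i$ at $x$ has contact of order exactly two there, and is transversal to all the curves elsewhere. The incidence variety is smooth at $(H,x)$. Over the strict henselization of $\bP_B$ at $H$, the covers therefore consist of trivial sheets and one irreducible double sheet. The double sheet is generically \'etale, also when $p=2$. Thus $G$ contains a transposition in the $i$-th factor which is trivial in the other factors. Its conjugates generate that factor.

It follows that the variety of hyperplanes $H\in\bP_B$, equipped with orderings of all these intersections, is geometrically irreducible. The Lang--Weil estimate \cite{LW} now gives the lemma.
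\end{proof}

Fix $1\leq r\leq d$ and a transversal family $E$. Let $Y_1,\dots,Y_l$ be distinct $r$-dimensional subvarieties, each a connected component of an intersection of $d-r$ members of $E$. For $r=d$ this means $l=1$ and $Y_1=\cX$. Put $Y=\bigcup_\alpha Y_\alpha$, and let $Y^\circ\subset Y$ be the set of points lying on exactly $d-r$ members of $E$. Each point of $Y^\circ$ lies on a single $Y_\alpha$.

A tuple $\sigma$ of $j\leq r$ hyperplanes is \emph{good} if $(E,\sigma)$ is transversal. We write $Y_\alpha\cap\sigma$ for the intersection of $Y_\alpha$ with all members of $\sigma$. For a good tuple it is smooth, and it is connected if $j<r$. If $j=r$, it consists of $e_\alpha=\deg_LY_\alpha$ points of $Y^\circ$.

Let $A_j$ be the $\bQ$-vector space generated by good $j$-tuples. Let $B_j$ be generated by the pairs $(P;\sigma)$ with $\sigma$ a good $j$-tuple and $P\in Y^\circ\cap\sigma$. On both spaces we have the differential $\partial$, the alternating sum of the omissions of one hyperplane. The empty tuple is allowed. Define
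\[\iota\colon A_r\to B_r,\qquad\iota(\sigma)=\sum_{P\in Y\cap\sigma}(P;\sigma).\]
Let $\varepsilon_\alpha\colon B_j\to A_j$ send $(P;\sigma)$ to $\sigma$ if $P\in Y_\alpha$, and to $0$ otherwise.

The next proposition is the heart of the paper.

\begin{proposition}\label{pr:key}
Let $z\in B_r$ satisfy $\varepsilon_\alpha\partial z=0$ for all $\alpha$. Then there is $g\in A_r$ such that $\partial g=0$ and $\partial\iota g=\partial z$.
\end{proposition}

\begin{proof}
Choose $\bF_Q$ so that $E$, the $Y_\alpha$, and all points and hyperplanes occurring in $z$ are rational. Let $T$ be the finite set of ordered good $r$-tuples $\sigma$ of rational hyperplanes such that all points of $Y\cap\sigma$ are rational. We show that for large $Q$, the pair $(\partial z,0)$ lies in the span of the pairs $(\partial\iota\sigma,\partial\sigma)$ with $\sigma\in T$. It suffices to prove this over $\bR$.

\textbf{Step 1.} Let $c$ and $a$ be real alternating functions on the rational generators of $B_{r-1}$ and $A_{r-1}$, respectively, such that
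\begin{equation}\label{eq:cocycle}
c(\partial\iota\sigma)+a(\partial\sigma)=0\qquad\text{for all }\sigma\in T.
\end{equation}
We must show that $c(\partial z)=0$. The following operations change neither \eqref{eq:cocycle} nor $c(\partial z)$:
\begin{itemize}
\item adding to $c$ a function of the form $c'\circ\partial$;
\item adding $a_\alpha\circ\varepsilon_\alpha$ to $c$ and subtracting $e_\alpha a_\alpha$ from $a$, for any alternating function $a_\alpha$;
\item adding to $a$ a function of the form $a'\circ\partial$.
\end{itemize}
Using the first two, make $c$ orthogonal for the counting measure to everything that may be added to it. Then do the same for $a$, using the third. Extend $c$ and $a$ by zero to tuples that are not good. We obtain
\begin{gather}
\sum_{P\in Y_\alpha}c(P;\sigma')=0\quad\text{for all $\alpha$ and all $(r-1)$-tuples }\sigma',\label{eq:meanP}\\
\sum_Hc(P;\tau,H)=0,\quad\sum_Ha(\tau,H)=0\quad\text{for all $P$ and all $(r-2)$-tuples }\tau.\label{eq:meanH}
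\end{gather}
Condition \eqref{eq:meanH} is empty if $r=1$. Here and below, sums run over rational objects and ordered tuples. Put
\[\mathcal N=\sum a(\sigma')^2+Q^{-1}\sum c(P;\sigma')^2.\]
It suffices to show that $\mathcal N=0$.

For $\sigma\in T$, let $\sigma_j$ be the tuple obtained by omitting the $j$-th entry, and put
\[F_j(\sigma)=a(\sigma_j)+\sum_{P\in Y\cap\sigma}c(P;\sigma_j).\]
Then \eqref{eq:cocycle} says that $\sum_j(-1)^jF_j=0$ on $T$. We show that the $F_j$ are almost orthogonal.

\textbf{Step 2.} Put $\kappa=\prod_\alpha1/e_\alpha!$. We claim that
\begin{equation}\label{eq:diagonal}
\sum_TF_j^2\geq\bigl(\kappa-O(Q^{-1/2})\bigr)Q^N\mathcal N.
\end{equation}
Fix a good $(r-1)$-tuple $\sigma'$. Abbreviate $a=a(\sigma')$ and $c(P)=c(P;\sigma')$. Apply Lemma \ref{le:split} to the curves $Y_\alpha\cap\sigma'$. By (B), requiring $(\sigma',H)$ to be good discards only a proportion $O(Q^{-1})$ of the hyperplanes in each $\bP_B$ with $B\subset Y^\circ$. So, up to factors $1+O(Q^{-1/2})$, the number of $H$ with $(\sigma',H)\in T$ is
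\begin{itemize}
\item $\kappa Q^N$ in total;
\item $\kappa e_\alpha Q^{N-1}$ among those through a given point of $Y^\circ\cap Y_\alpha\cap\sigma'$;
\item $\kappa e_\alpha(e_\beta-\delta_{\alpha\beta})Q^{N-2}$ among those through two distinct such points, lying on $Y_\alpha$ and $Y_\beta$.
\end{itemize}
Expand the square in $\sum_H\bigl(a+\sum_{P\in H}c(P)\bigr)^2$. The diagonal terms contribute at least
\[(\kappa-O(Q^{-1/2}))\,Q^N\Bigl(a^2+Q^{-1}\sum c(P)^2\Bigr).\]
By \eqref{eq:meanP}, the main parts of the other terms add up to $O(Q^{N-2}\sum c(P)^2)$. Their errors are
\[O\Bigl(Q^{N-3/2}|a|\sum|c(P)|+Q^{N-5/2}\bigl(\textstyle\sum|c(P)|\bigr)^2\Bigr).\]
There are $O(Q)$ points $P$, so Cauchy--Schwarz bounds this by $O(Q^{N-1/2})(a^2+Q^{-1}\sum c(P)^2)$. Summing over $\sigma'$ gives \eqref{eq:diagonal}.

\textbf{Step 3.} Suppose that $r\geq2$, and fix a good $(r-2)$-tuple $\tau$. We bound the norms of some incidence matrices.

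Let $B$ be empty or consist of one rational point of $Y^\circ\cap\tau$, and put $b=\#B$. The \emph{columns} are all the rational hyperplanes $H'\in\bP_B$. Let $\nu\asymp Q^{N-b}$ be their number. We use two kinds of \emph{rows}, indexed by $u\in\{0,1\}$.
\begin{itemize}
\item For $u=0$, a row is a rational $H\in\bP_B$ with $(\tau,H)$ good.
\item For $u=1$, fix $\alpha$. A row is such an $H$ together with a rational point $P\notin B$ of $Y^\circ\cap Y_\alpha\cap\tau\cap H$.
\end{itemize}
Let $M$ be the matrix whose entry is $1$ if $(\tau,H,H')\in T$ and, when $u=1$, also $P\in H'$. The other entries are $0$. By Lemma \ref{le:split} and (B), each row sum is $\rho\nu(1+O(Q^{-1/2}))$. Here
\[\rho=Q^{-u}\prod_\beta\frac1{(e_\beta-n_\beta)!},\]
where $n_\beta$ is the number of prescribed points ($B$, and $P$ if $u=1$) on $Y_\beta$. The number $\rho$ does not depend on the row.

Call two rows \emph{unrelated} if $H_2$ contains none of the curves $Y_\beta\cap\tau\cap H_1$ and, when $u=1$, also $P_1\notin H_2$ and $P_2\notin H_1$. For unrelated rows, the $2l$ curves $Y_\beta\cap\tau\cap H_i$ are distinct. Lemma \ref{le:split}, applied to all of them at once, and (B) show that the scalar product of the two rows is $\rho^2\nu(1+O(Q^{-1/2}))$.

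There are $O(Q^{N-b+u})$ rows, and a given row is related to $O(Q^{N-b+u-1})$ of them. By \eqref{eq:jets}, related rows have scalar product $O(\rho^2\nu)$ unless $u=1$ and $P_1=P_2$. This last case occurs for $O(Q^{N-b-1})$ rows, and the scalar product is then $O(Q^{-1}\nu)$.

Let $J$ be the matrix with all entries equal to $1$. The estimates above show that in each row of $(M-\rho J)(M-\rho J)^{\mathrm t}$, the absolute values of the entries add up to $O(Q^{2N-2b-u-1/2})$. This bounds the operator norm. Hence, for every function $f$ on the rows and every function $h$ on the columns with $\sum h=0$,
\begin{equation}\label{eq:mixing}
|f^{\mathrm t}Mh|=O\bigl(Q^{N-b-u/2-1/4}\bigr)\,\|f\|\,\|h\|,
\end{equation}
where $\|\ \|$ is the Euclidean norm.

\textbf{Step 4.} We claim that for $i\neq j$,
\begin{equation}\label{eq:off}
\sum_TF_iF_j=O(Q^{N-1/4})\,\mathcal N.
\end{equation}
Put $a_\tau(H)=a(\tau,H)$ and $c_\tau(P,H)=c(P;\tau,H)$. Up to sign, the left side of \eqref{eq:off} is
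\[\sum_\tau\ \sum_{(\tau,H,H')\in T}\Bigl(a_\tau(H)+\sum_Pc_\tau(P,H)\Bigr)\Bigl(a_\tau(H')+\sum_{P'}c_\tau(P',H')\Bigr),\]
where $P$ and $P'$ run through $Y\cap\tau\cap H\cap H'$. Fix $\tau$ and expand.

For the product of the two $a$-terms, apply \eqref{eq:mixing} with $b=u=0$ and $f=h=a_\tau$. This is allowed by \eqref{eq:meanH}, and gives $O(Q^{N-1/4})\|a_\tau\|^2$.

For the terms containing $c_\tau(P',H')$, apply \eqref{eq:mixing} with $B=\{P'\}$ and $h=c_\tau(P',\cdot)$. Then sum over $P'$ by Cauchy--Schwarz. We have $\sum_{P'}\|h\|^2=\|c_\tau\|^2$, and each $H$ with $(\tau,H)$ good contains $O(Q)$ of the points $P'$. The results are as follows.
\[\begin{array}{l|c|c|l}
f&u&\sum_{P'}\|f\|^2&\text{total}\\\hline
a_\tau(H)&0&O(Q)\|a_\tau\|^2&O(Q^{N-3/4})\|a_\tau\|\,\|c_\tau\|\\
c_\tau(P',H)&0&\|c_\tau\|^2&O(Q^{N-5/4})\|c_\tau\|^2\\
c_\tau(P,H),\ P\neq P'&1&O(Q)\|c_\tau\|^2&O(Q^{N-5/4})\|c_\tau\|^2
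\end{array}\]
The remaining term, $c_\tau(P,H)a_\tau(H')$, is symmetric to the first line. Each bound is
\[O(Q^{N-1/4})\bigl(\|a_\tau\|^2+Q^{-1}\|c_\tau\|^2\bigr).\]
Summing over $\tau$ gives \eqref{eq:off}.

\textbf{Step 5.} By \eqref{eq:diagonal} and \eqref{eq:off},
\[0=\sum_T\Bigl(\sum_j(-1)^jF_j\Bigr)^2\geq\bigl(r\kappa-O(Q^{-1/4})\bigr)Q^N\mathcal N.\]
The implied constant does not depend on $c$, $a$ or $Q$. So $\mathcal N=0$ once $Q$ is large.
\end{proof}

\section{Logarithmic differential forms}\label{ss:log}

We now use Proposition \ref{pr:key} to replace the divisors in a system of residues by hyperplanes, one at a time. To keep track of this, we allow an entry of a corner to carry a \emph{mark}, provided that it is a hyperplane. The marks are part of the data.

\begin{definition}
A \emph{chain} is a $\bQ$-linear combination of such corners. The boundary of a corner is the formal sum
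\[\beta(P;D_1,\dots,D_d)=\sum_i(-1)^i(\Gamma_i;D_1,\dots,\widehat{D_i},\dots,D_d),\]
where $\Gamma_i$ is the connected component through $P$ of the curve $\bigcap_{j\neq i}D_j$. We distinguish two kinds of chains.
\begin{enumerate}
\item A \emph{relation} is a chain $\sum_i(-1)^i(P;D_0,\dots,\widehat{D_i},\dots,D_d)$, where $D_0,\dots,D_d$ pass through $P$ and any $d$ of them are transversal.
\item For a transversal $d$-tuple, put $\langle D_1,\dots,D_d\rangle=\sum_P(P;D_1,\dots,D_d)$, summed over the whole intersection. A \emph{symbol chain} is a chain $\sum_\mu n_\mu\langle D^\mu_1,\dots,D^\mu_d\rangle$ such that $\sum_\mu n_\mu D^\mu_1\wedge\dots\wedge D^\mu_d$ lies in the $d$-th exterior power of the $\bQ$-span of the principal divisors.
\end{enumerate}
\end{definition}

Note that relations have boundary zero.

\begin{proposition}\label{pr:chain}
Every chain $z$ with $\beta z=0$ is a linear combination of relations and symbol chains.
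\end{proposition}

\begin{proof}
\textbf{Step 1.} We begin with a coning construction. Consider a chain $(P;E',w)$, where $E'$ is a fixed tuple of $d-r$ unmarked divisors and $w$ is a linear combination of marked $r$-tuples. Assume that $r=0$ or $\partial w=0$. By (B), there is a hyperplane $H_*$ through $P$ which is transversal together with any $d-1$ entries of any corner that occurs. Mark it. Modulo relations,
\[(P;E',w)\equiv\sum_i\pm(P;E'_1,\dots,\widehat{E'_i},\dots,E'_{d-r},w,H_*)\ \pm\ (P;E',\partial w,H_*).\]
The last term vanishes. So our chain is congruent to one whose corners have $r+1$ marks, and to zero if $r=d$.

\textbf{Step 2.} Suppose that all corners of $z$ have at least $r$ marks. We subtract relations, and symbol chains of boundary zero, so that all corners have at least $r+1$ marks. Doing this for $r=0,\dots,d$ proves the proposition. For $r=0$ it is Step 1, so let $r\geq1$.

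Group the corners with exactly $r$ marks according to their set of unmarked entries. Consider one group, with unmarked entries $D_1,\dots,D_{d-r}$. For large $m$, choose general divisors $R_i\in|L^m(-D_i)|$ and $S_i\in|L^m|$. Let $E$ be the family of all $D_i,R_i,S_i$. By Bertini's theorem, $E$ is transversal and the marked tuples in our group are good. Let the $Y_\alpha$ be the connected components of all intersections
\[E'_1\cap\dots\cap E'_{d-r},\qquad E'_i\in\{D_i,R_i,S_i\}.\]
Our group defines an element $z_0\in B_r$, supported on the components of $\bigcap_iD_i$.

The terms of $\beta z$ with $r-1$ marks arise only by omitting a marked entry from a corner with $r$ marks. Since the curves $Y_\alpha\cap\sigma'$ are connected, their vanishing says that $\varepsilon_\alpha\partial z_0=0$ for all $\alpha$. Let $g$ be given by Proposition \ref{pr:key}. Expanding multilinearly, put
\[s=\langle D_1+R_1-S_1,\ \dots,\ D_{d-r}+R_{d-r}-S_{d-r},\ g\rangle,\]
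where the entries of $g$ are marked and the others are not.

Each $D_i+R_i-S_i$ is principal. Since $\partial g=0$, we have $g=\partial(H_0\wedge g)$ in the exterior algebra on the set of hyperplanes, for any $H_0$. So $g$ is a combination of products $(H_1-H_0)\wedge\dots\wedge(H_r-H_0)$. Hence $s$ is a symbol chain.

Next, $\beta s=0$. Omitting the $i$-th unmarked entry gives each curve $\Gamma$ a coefficient proportional to $\deg(D_i+R_i-S_i)|_\Gamma=0$. Omitting marked entries gives it $\deg L|_\Gamma$ times a coefficient of $\partial g=0$.

Finally, subtract $s$ from our group. Since $\partial\iota g=\partial z_0$, the result is a sum over points $P\in Y^\circ$ of chains $(P;E',w)$ with $\partial w=0$. Step 1 applies to each of them. Now repeat this for every group.
\end{proof}

\begin{theorem}\label{th:rigid}
Let $\cU$ be a connected smooth variety over $\bF$ of dimension $d$, and let $\omega\in H^d_\rig(\cU)_{2d}$. There is an \'etale morphism $\cU'\to\cU$, with $\cU'$ nonempty, connected and affine, on which $\omega$ becomes a $\bC_p$-linear combination of classes $\dlog f_1\cup\dots\cup\dlog f_d$ with $f_i\in\cO(\cU')^\times$.
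\end{theorem}

\begin{proof}
We may assume $d\geq1$. Over a perfect field, the alterations of \cite[Theorem 4.1]{dJ} can be chosen generically \'etale. So we may assume that $\cU=\cX\setminus D$ as in Section \ref{ss:rigid}.

The residue theorem on the curves of the stratification gives $\beta z_\omega=0$. By Proposition \ref{pr:chain}, extended linearly over $\bC_p$, the chain $z_\omega$ is congruent modulo relations to $s=\sum n_\mu\langle D^\mu_1,\dots,D^\mu_d\rangle$, where
\[\sum_\mu n_\mu D^\mu_1\wedge\dots\wedge D^\mu_d=\sum_jc_j\operatorname{div}f_{j1}\wedge\dots\wedge\operatorname{div}f_{jd}\]
for some rational functions $f_{ji}$ and constants $c_j\in\bC_p$. Put $\lambda=\sum_jc_j\dlog f_{j1}\cup\dots\cup\dlog f_{jd}$.

Choose a generically \'etale alteration $\pi\colon\cX'\to\cX$ and a strict normal crossing divisor $D'$ containing the preimages of all the finitely many divisors involved. Let $\xi=(P';D'_1,\dots,D'_d)$ be a corner of $D'$.

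We claim that $\mathrm{ev}_\xi$ kills the relations used. Consider one at $P=\pi(P')$. Local equations of $D_0,\dots,D_d$ satisfy $\sum u_it_i=0$, and all $u_i$ are units because any $d$ of the $t_i$ form a regular system of parameters. At $P'$, each $\pi^*(u_it_i)$ is a unit times a monomial with exponent $m_\xi(D_i)$. As their sum vanishes, the lexicographically smallest exponent occurs twice. Up to sign, the value of $\mathrm{ev}_\xi$ on the relation is the determinant of the $d+1$ vectors $(1,m_\xi(D_i))$. Two of them coincide, which proves the claim.

We have $m_\xi(G)=0$ if $\pi(P')\notin G$. Hence $\mathrm{ev}_\xi\langle D_1,\dots,D_d\rangle=\det(m_\xi(D_i))$ in all cases. With Lemma \ref{le:pullback}, we obtain
\[\Res_\xi\pi^*\omega=\mathrm{ev}_\xi(z_\omega)=\mathrm{ev}_\xi(s)=\sum_jc_j\det\bigl(m_\xi(\operatorname{div}f_{ji})\bigr)_i=\Res_\xi\pi^*\lambda.\]
Both classes have weight $2d$. By Lemma \ref{le:injective}, $\pi^*\omega=\pi^*\lambda$ on $\cX'\setminus D'$. Take for $\cU'$ a nonempty affine open subset on which $\pi$ is \'etale.
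\end{proof}

To return to analytic spaces, we recall the local description of the weights from \cite[Definitions 3.3 and 3.8, Lemma 3.6 and its proof, Lemma 3.11]{Liu}. Let $x\in X$, $s=s(x)$ and $t=t(x)$. Every \'etale neighborhood of $x$ is refined by a \emph{fundamental chart} $(\mathbf D\times W,y)$, which has the following properties.
\begin{itemize}
\item $\mathbf D$ is an open polydisc of dimension $n-s-t$.
\item There are an affine strictly semistable scheme $\cY$ of relative dimension $s+t$ over the integers of a finite extension of $\bQ_p$, and a smooth stratum $\cD$ of dimension $s$ in its special fiber. The space $W$ is an open neighborhood of the tube $]\cD[$ in $\cY^\an_{\bC_p}$. The point $y$ lies over $0\in\mathbf D$ and over the generic point of $\cD$.
\item After shrinking, $\cD$ is defined by $T_0=\dots=T_t=0$, where $T_0\cdots T_t$ is a uniformizer. The locus $V\subset{]\cD[}$ where $|T_0|=\dots=|T_t|$ is an affinoid domain with smooth reduction $\Gm^t\times\cD$. Restriction to $\{0\}\times V$ gives an isomorphism of algebras
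\begin{equation}\label{eq:chart}
H^\bullet_\dr\bigl(\mathbf D\times(W,]\cD[)\bigr)\xrightarrow{\ \sim\ }H^\bullet_\rig(\Gm^t\times\cD).
\end{equation}
The left side is the cohomology of the germ along the tube.
\end{itemize}
The weight $w$ parts of the groups \eqref{eq:chart} in degree $q$ map to the \'etale stalk of $(\sH^q_X)_w$ at $x$. As the chart varies, their images exhaust it.

\begin{proof}[Proof of Theorem \ref{th:log} in the \'etale topology]
Represent a germ of $(\sH^n_X)_{2n}$ at $x$ by a class in $H^n_\rig(\Gm^t\times\cD)_{2n}$. This group vanishes if $s+t<n$. If $s+t=n$, the K\"unneth formula writes the class as the product of $\dlog T_1\wedge\dots\wedge\dlog T_t$ with some $\omega\in H^s_\rig(\cD)_{2s}$.

By Theorem \ref{th:rigid}, $\omega$ becomes logarithmic on an \'etale $\cD'\to\cD$ with $\cD'$ affine and connected. After a finite unramified extension of the ground ring, this morphism lifts to an \'etale morphism $\cY'\to\cY$ of affine schemes. The point $y$ lifts as well, so we get a new fundamental chart. The isomorphisms \eqref{eq:chart} for the two charts are compatible with pullback.

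The finitely many units on $\cD'$ that occur lift to functions on $\cY'$. They are invertible after shrinking $\cY'$ around $\cD'$. Under \eqref{eq:chart}, $\dlog$ of a lift corresponds to $\dlog$ of the unit. So our germ lies in $\Upsilon^n_X$. The opposite inclusion is part of \cite[Theorem 1.1]{Liu}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{th:log} in the analytic topology]
The analytic stalk of $(\sH^n_X)_{2n}$ embeds into the \'etale stalk. So only points with $s(x)+t(x)=n$ matter. At such a point, $F=\cO_{X,x}$ is a field \cite[Example 3.2.10]{Duc}.

Let $\omega$ be a germ of an $n$-form at $x$ whose class has weight $2n$. By the \'etale case, there is a finite Galois cover of germs, with local ring $F'$ and group $G$, on which
\[\omega=\sum_jc_j\dlog\theta_j+\rd\eta,\qquad c_j\in\bC_p,\quad\theta_j\in K^M_n(F').\]
Sum this identity over $G$. The form $\sum_{g\in G}g\eta$ descends to $x$. The element $\sum_{g\in G}g\theta_j$ is the image of the Milnor norm $N_{F'/F}\theta_j\in K^M_n(F)$; see \cite{BT}. Therefore $|G|\,\omega$ is logarithmic modulo an exact form.
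\end{proof}

\section{Weight decomposition of the de Rham complex}\label{ss:weight}

We use the motivic Hyodo--Kato theorem of Binda, Gallauer and Vezzani \cite[\S4]{BGV}, together with the overconvergent realization of \cite{Vez}. Motives have rational coefficients. The statement we need is this.
\begin{itemize}
\item[(HK)] There is an exact symmetric monoidal functor $\Psi$ from compact rigid analytic motives over $\bC_p$ to compact motives over $\bF$. For a quasi-compact smooth formal scheme, it sends the motive of the generic fiber to that of the special fiber. The overconvergent de Rham realization is monoidally equivalent to the composite of $\Psi$ with the rigid realization. For smooth formal schemes, this equivalence is the usual comparison.
\end{itemize}
Splitting a complex multiplicatively by Frobenius weights is an idea of Deligne. See \cite{PZ} for a recent use in rigid geometry. We apply it locally on $X$.

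\begin{proposition}\label{pr:derived}
In the derived category of sheaves of $\bC_p$-vector spaces on $X$, there is a decomposition
\[\Omega^\bullet_X\simeq\bigoplus_{w=0}^{2n}\Omega_w\]
such that the product maps $\Omega_w\otimes\Omega_{w'}$ to $\Omega_{w+w'}$, and the $q$-th cohomology sheaf of $\Omega_w$ is $(\sH^q_X)_w$. Moreover,
\[\Omega_0\simeq\bC_p\qquad\text{and}\qquad\Omega_{2n}\simeq\Upsilon^n_X[-n].\]
\end{proposition}

\begin{proof}
\textbf{Step 1.} Over a finite field, the rigid realization of a compact motive is a perfect complex with a linear Frobenius automorphism $\phi$. Its eigenvalues are Weil numbers. Complexes of $\bC_p[\phi^{\pm1}]$-modules with disjoint supports are derived orthogonal. So the realization splits canonically by weights, in a way that is compatible with tensor products and with replacing $\phi$ by a power. Passing to the limit over finite fields, we get a symmetric monoidal grading of the rigid realization over $\bF$.

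Let $V\subset X$ be a compact strictly analytic domain. Its overconvergent de Rham complex is $\RG_\dr(X,V)=\RG(V,\Omega^\bullet_X|_V)$. By (HK), this complex acquires a finite grading which is multiplicative and coherently functorial in $V$. For $U\subset X$ open, we have
\[\RG(U,\Omega^\bullet_X)=\mathrm R\!\varprojlim_{V\subset U}\RG_\dr(X,V).\]
Define $\Omega_w$ by taking the limit of the summands of weight $w$. It is a retract of the sheaf $U\mapsto\RG(U,\Omega^\bullet_X)$, hence a direct summand of $\Omega^\bullet_X$ in the derived category. Computing stalks on compact neighborhoods, we see that $\sH^q_X$ is the direct sum of the $q$-th cohomology sheaves of the $\Omega_w$.

\textbf{Step 2.} A germ at $x$ of the $q$-th cohomology sheaf of $\Omega_w$ comes from a class of weight $w$ on a compact neighborhood of $x$. Choose a fundamental chart that maps into this neighborhood. By functoriality and (HK), the restriction of the class to the affinoid $\{0\}\times V$ in \eqref{eq:chart} has Frobenius weight $w$. So the germ lies in $(\sH^q_X)_w$. Both families of subsheaves decompose $\sH^q_X$, so they coincide.

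\textbf{Step 3.} The sheaf $(\sH^q_X)_w$ vanishes unless $q\leq w\leq2q$ and $0\leq q\leq n$. Hence $\Omega_w=0$ unless $0\leq w\leq2n$. For $w=0$ only $q=0$ contributes, and $\sH^0_X=\bC_p$. For $w=2n$ only $q=n$ contributes, and Theorem \ref{th:log} applies.
\end{proof}

\section{Poincar\'e duality and cohomological triviality}\label{ss:duality}

We need three known results.
\begin{enumerate}[(a)]
\item The complex $(\sA^{q,\bullet}_X,\rd'')$ is a fine resolution of its kernel in degree zero \cite{CLD,Jel16}. For $q=0$ the kernel is $\bR$. By \cite[Theorem 1.4]{Liu}, after tensoring with $\bC_p$ it becomes $\Upsilon^q_X$, compatibly with products and with symbols.
\item Integration is a linear functional on $H^{n,n}_{\sA,c}(U)$ for every open $U\subset X$, by Stokes' formula \cite{CLD}. It is nonzero if $U\neq\emptyset$. Indeed, $U$ contains an open polyannulus, and we can pull back a bump form from its tropicalization.
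\item Let $U$ be a connected smooth Stein space of dimension $n$. Then $H^{2n}_c(U,\Omega^\bullet_U)$ has dimension one, and the cup product identifies $H^i(U,\Omega^\bullet_U)$ with the linear dual of $H^{2n-i}_c(U,\Omega^\bullet_U)$. See \cite[\S4]{GK00} and \cite{GK02}, and \cite{AGN} for the ground field $\bC_p$. The compactly supported group is an inductive limit of finite-dimensional spaces, so its continuous dual is its full linear dual.
\end{enumerate}
Since $X$ has no boundary, each of its points has arbitrarily small neighborhoods which are closed subspaces of open polydiscs. So connected Stein open subsets form a basis of the topology.

\begin{proof}[Proof of Theorem \ref{th:duality}]
\textbf{Step 1.} Let $U\subset X$ be a connected Stein open subset. By Proposition \ref{pr:derived} and (a), the line $H^{2n}_c(U,\Omega^\bullet_X)$ has the direct summand
\[H^{2n}_c(U,\Omega_{2n})=H^n_c(U,\Upsilon^n_X)=H^{n,n}_{\sA,c}(U)\otimes_\bR\bC_p.\]
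By (b), this summand is nonzero. So it is the whole line, and integration identifies it with $\bC_p$.

It follows that $\Omega_w$ and $\Omega_{w'}$ are orthogonal under the pairing in (c) unless $w+w'=2n$. Take $w=2n$ and $w'=0$. The product $\Omega_{2n}\otimes\Omega_0\to\Omega_{2n}$ is multiplication by constants. So cup product and integration give isomorphisms
\begin{equation}\label{eq:stein}
H^q(U,\Upsilon^n_X)\xrightarrow{\ \sim\ }\Hom_\bR\bigl(H^{n-q}_c(U,\bR),\bC_p\bigr).
\end{equation}

\textbf{Step 2.} For a real vector space $\Lambda$, put
\[\sE^q_\Lambda(U)=\Hom_\bR\bigl(\Gamma_c(U,\sA_X^{0,n-q}),\Lambda\bigr).\]
These are flabby sheaves, because the $\sA^{0,\bullet}_X$ are c-soft. They form a complex under the transpose of $\rd''$. With the usual signs, integration gives a morphism of complexes
\[I_\Lambda\colon\sA^{n,\bullet}_X\otimes_\bR\Lambda\to\sE^\bullet_\Lambda,\]
which is functorial in $\Lambda$. On the cohomology of a connected Stein open subset, $I_{\bC_p}$ induces \eqref{eq:stein}. Thus $I_{\bC_p}$ is a quasi-isomorphism of complexes of sheaves.

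As a real vector space, $\bR$ is a direct summand of $\bC_p$. So $I_\bR$ is a retract of $I_{\bC_p}$, and is a quasi-isomorphism too. On the paracompact space $X$, both complexes consist of acyclic sheaves. Taking global sections proves the theorem.
\end{proof}

\begin{proof}[Proof of Theorem \ref{th:compare}]
The complex $\Omega_{2q}$ has no cohomology sheaves below degree $q$. For any sheaf $\mathscr F$, we therefore have
\begin{equation}\label{eq:hom}
\Hom(\mathscr F[-q],\Omega_{2q})=\Hom\bigl(\mathscr F,(\sH^q_X)_{2q}\bigr).
\end{equation}
In particular, the inclusion of $\Upsilon^q_X$ lifts uniquely to a morphism $\Upsilon^q_X[-q]\to\Omega_{2q}$. By \eqref{eq:hom} again, these lifts are compatible with products. Since $X$ is compact, (a) gives $H^{q'}(X,\Upsilon^q_X)=H^{q,q'}_\sA(X)\otimes_\bR\bC_p$. We define $\gamma$ to be the induced map on cohomology. Part (1) is the last assertion of Proposition \ref{pr:derived}.

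For (2), let $\sK^q$ be the sheaf of rational Milnor $K$-theory. Bloch's formula attaches to $\cZ$ a class in $H^q(\cX,\sK^q)$. By definition \cite[Definition 5.7]{Liu} and by (a), $\cl_\sA(\cZ)$ is its image under $\sK^q\to\Upsilon^q_X$. Up to sign, $\cl_\dr(\cZ)$ is its image under $\dlog\colon\sK^q[-q]\to\Omega^\bullet_X$. By \eqref{eq:hom}, the component of $\dlog$ in $\Omega_{2q}$ is the composite $\sK^q[-q]\to\Upsilon^q_X[-q]\to\Omega_{2q}$. This proves (2).

For (3), let $\omega\in H^{n-q,q'}_\sA(X)$. Then $\gamma(\cl_\sA(\cZ)\wedge\omega)=0$ by (2), so $\cl_\sA(\cZ)\wedge\omega=0$ by (1). For $q'=n-q$, we conclude with the formula $\int_{\cZ^\an}\omega=\int_X\cl_\sA(\cZ)\wedge\omega$ of \cite[Theorem 5.8]{Liu}.
\end{proof}

\begin{proof}[Proof of Corollary \ref{co:proper}]
The de Rham cohomology of a proper smooth space has finite dimension. By Theorem \ref{th:compare}(1), so do $H^{n,q}_\sA(X)$ and $H^{0,n-q}_\sA(X)$. Theorem \ref{th:duality} then says that their pairing is perfect. If $X$ is connected, integration identifies $H^{n,n}_\sA(X)$ with $\bR$. It sends the class of a zero-cycle to its degree \cite[Corollary 5.9]{Liu}.
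\end{proof}

\begin{thebibliography}{Ber07}
\bibitem[AGN]{AGN} P.~Achinger, S.~Gilles and W.~Nizio\l, \emph{Compactly supported $p$-adic pro-\'etale cohomology of analytic varieties}, preprint, 2025.
\bibitem[BT]{BT} H.~Bass and J.~Tate, \emph{The Milnor ring of a global field}, in Algebraic $K$-theory II, Lecture Notes in Math. 342, Springer, 1973, 349--446.
\bibitem[Ber00]{Ber00} V.~Berkovich, \emph{An analog of Tate's conjecture over local and finitely generated fields}, Int. Math. Res. Not. (2000), 665--680.
\bibitem[Ber07]{Ber07} V.~Berkovich, \emph{Integration of one-forms on $p$-adic analytic spaces}, Ann. of Math. Stud. 162, Princeton, 2007.
\bibitem[BGV]{BGV} F.~Binda, M.~Gallauer and A.~Vezzani, \emph{Motivic monodromy and $p$-adic cohomology theories}, arXiv:2306.05099.
\bibitem[CLD]{CLD} A.~Chambert-Loir and A.~Ducros, \emph{Formes diff\'erentielles r\'eelles et courants sur les espaces de Berkovich}, arXiv:1204.6277.
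\bibitem[dJ]{dJ} A.~J.~de Jong, \emph{Smoothness, semi-stability and alterations}, Publ. Math. IH\'ES 83 (1996), 51--93.
\bibitem[Duc]{Duc} A.~Ducros, \emph{Families of Berkovich spaces}, Ast\'erisque 400 (2018).
\bibitem[Gar]{Gar} H.~Garland, \emph{$p$-adic curvature and the cohomology of discrete subgroups of $p$-adic groups}, Ann. of Math. 97 (1973), 375--423.
\bibitem[GK00]{GK00} E.~Gro\ss e-Kl\"onne, \emph{Rigid analytic spaces with overconvergent structure sheaf}, J. Reine Angew. Math. 519 (2000), 73--95.
\bibitem[GK02]{GK02} E.~Gro\ss e-Kl\"onne, \emph{Finiteness of de Rham cohomology in rigid analysis}, Duke Math. J. 113 (2002), 57--91.
\bibitem[Jan]{Jan} U.~Jannsen, \emph{Mixed motives and algebraic $K$-theory}, Lecture Notes in Math. 1400, Springer, 1990.
\bibitem[Jel16]{Jel16} P.~Jell, \emph{A Poincar\'e lemma for real-valued differential forms on Berkovich spaces}, Math. Z. 282 (2016), 1149--1167.
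\bibitem[Jel19]{Jel19} P.~Jell, \emph{Tropical Hodge numbers of non-archimedean curves}, Israel J. Math. 229 (2019), 287--305.
\bibitem[JSS]{JSS} P.~Jell, K.~Shaw and J.~Smacka, \emph{Superforms, tropical cohomology, and Poincar\'e duality}, Adv. Geom. 19 (2019), 101--130.
\bibitem[JW]{JW} P.~Jell and V.~Wanner, \emph{Poincar\'e duality for the tropical Dolbeault cohomology of non-archimedean Mumford curves}, J. Number Theory 187 (2018), 344--371.
\bibitem[LW]{LW} S.~Lang and A.~Weil, \emph{Number of points of varieties in finite fields}, Amer. J. Math. 76 (1954), 819--827.
\bibitem[LS]{LS} B.~Le Stum, \emph{Rigid cohomology}, Cambridge Tracts in Math. 172, Cambridge, 2007.
\bibitem[Liu]{Liu} Y.~Liu, \emph{Weight decomposition of de Rham cohomology sheaves and tropical cycle classes for non-Archimedean spaces}, arXiv preprint, February 2017.
\bibitem[PZ]{PZ} A.~Petrov and B.~Zavyalov, \emph{Formality for rigid-analytic spaces satisfying the weight-monodromy conjecture}, arXiv:2607.14517.
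\bibitem[Vez]{Vez} A.~Vezzani, \emph{The Monsky--Washnitzer and the overconvergent realizations}, Int. Math. Res. Not. (2018), 3443--3489.
\end{thebibliography}

\end{document}
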